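# Infinitely many positive solutions of supercritical equations on non-simply connected domains and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge5$ there is $p_n>\frac{n+2}{n-2}$, depending only on $n$, with the following property. For every fixed $p\in(\frac{n+2}{n-2},p_n)$, the Dirichlet problem for $-\Delta u=u^p$ has infinitely many positive solutions in every smooth bounded domain of $\mathbb R^n$ that is not simply connected. The same holds for every coercive equation $-\Delta_gu+hu=u^p$ on a closed manifold, if the manifold is not simply connected or the metric is generic. The solutions are closed chains of bubbles that concentrate along a curve.

## 1. Introduction

Throughout, $(M,g)$ is either a closed connected smooth Riemannian $n$-manifold or the closure of a smooth bounded domain of $\mathbb R^n$. The function $h$ is Hölder continuous, and $-\Delta_g+h$ is coercive. We study

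$$-\Delta_g u+hu=u^p,\quad u>0\ \text{ in } M\setminus\partial M,\qquad u=0\ \text{ on }\partial M, \tag{1.1}$$

for $p$ above the Sobolev exponent $q=\frac{n+2}{n-2}$.

### Previous results

*Domains, with $h=0$.* Bahri and Coron [BC] proved that (1.1) is solvable for $p=q$ if the domain has nontrivial reduced $\mathbb Z_2$-homology. Rabinowitz asked whether topology also forces existence for $p>q$ (see [Br]). Passaseo [Pa] showed that it does not for $p\ge\frac{n+1}{n-3}$: there is then no solution in a solid torus.

The known existence results for $p>q$ require special geometry:

- symmetry, as in [WY] and the survey [CP];
- small holes or other singular perturbations of the domain [dPFM, dPW, MP];
- a nondegenerate boundary geodesic satisfying a curvature condition, with $n\geq 8$ and $p\uparrow\frac{n+1}{n-3}$ away from resonant values [dPMP].

*Closed manifolds.* Micheletti, Pistoia and Vétois [MPV] found solutions concentrating at a point as $p\downarrow q$, under conditions relating $h$ to the scalar curvature. Dávila, Pistoia and Vaira [DPV] found, for $n\ge8$, solutions concentrating along a simple nondegenerate closed geodesic as $p\to\frac{n+1}{n-3}$. They assume a nonresonance condition on $p$ and nondegenerate solvability of a singular ODE involving $h$ and the curvature. Deng, Musso and Pistoia [DMP] extended this to minimal submanifolds. In these theorems the admissible exponents depend on $(M,g,h)$.

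### New results

Put
$$\alpha=\frac2{p-1},\qquad \beta=n-2-2\alpha .$$
Then $0<\beta<1$ exactly when $q<p<\frac{n+1}{n-3}$.

**Theorem 1.1.** *For each $n\ge5$ there is $p_n>q$, depending only on $n$, such that the following holds for every $p\in(q,p_n)$. Assume that either*

*(I) $M$ is not simply connected, or*

*(II) $M$ is closed and contains a simple nondegenerate closed geodesic $\gamma$.*

*Then (1.1) has infinitely many classical solutions. More precisely, for every large integer $m$ there is a solution $u_m$ with $\max u_m\asymp m^\alpha$. Along subsequences, $m^{\beta-1}u_m^{p+1}\,dv_g$ converges to a positive multiple of arclength measure on a closed curve. This curve is a shortest noncontractible loop in case (I), and it is $\gamma$ in case (II).*

For $q<p<p_n$, case (I) answers Rabinowitz's question positively for all non-simply connected domains. To my knowledge it is the first existence theorem for the supercritical Dirichlet problem under a purely topological hypothesis. Case (II) shows that concentration along geodesics occurs at a fixed exponent, with no nonresonance condition and no relation between $h$ and the curvature.

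**Corollary 1.2.** *Let $n\ge5$ and $q<p<p_n$.*

*(a) On every closed $n$-manifold, for a generic metric, (1.1) has infinitely many solutions for every $h$ with $-\Delta_g+h$ coercive.*

*(b) On the round sphere $S^n$, the equation $-\Delta u+\lambda u=u^p$ has infinitely many positive solutions, with unbounded maxima, for every $\lambda>0$.*

*Proof.* (a) A closed geodesic exists by the Lyusternik–Fet theorem. For a generic metric all prime closed geodesics are nondegenerate (Abraham, Anosov) and simple [Ra]. (b) Apply (I) to $\mathbb{RP}^n$ and lift. ∎

In contrast, for $p\le q$ and small $\lambda$ the equation in (b) has only the constant positive solution [GS, BV].

Our $p_n$ is not explicit. By Passaseo's example it cannot exceed $\frac{n+1}{n-3}$, and we do not prove that it can be taken equal to this value. We do not treat $n=3,4$ or simply connected domains.

### Method

Section 2 constructs a periodic entire solution $U$, a straight chain of bubbles, and computes its linear response when the bubbles are displaced. This is the only place where $p$ must be close to $q$. Section 3 bends the chain along a closed polygon with $m$ vertices and computes the force on each vertex. The reduced energy is close to $\int|\dot\gamma|^\beta$, so it is unstable in about $m$ longitudinal directions. Section 4 finds a critical point by means of an isolating block.

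We use the number of bubbles as the large parameter, as Wei and Yan do [WY]. Lattices of bubbles appear in [LWX], and Delaunay surfaces along closed geodesics [Ma] are a geometric analogue. The last step is Ważewski's principle (see [Co]).

## 2. The straight chain

Write $\langle z\rangle=1+|z|$. Let $\Gamma(z)=\omega_n|z|^{2-n}$ be the fundamental solution of $-\Delta$, and let $\mathcal Nf=\Gamma*f$. Let $w=w_0(1+|z|^2)^{-(n-2)/2}$ solve $-\Delta w=w^q$, and put $\Lambda w=w+\frac2{n-2}z\cdot\nabla w$. We use the following standard fact.

**(K)** *The bounded solutions of $\Delta\psi+qw^{q-1}\psi=0$ in $\mathbb R^n$ are spanned by $\partial_1w,\dots,\partial_nw,\Lambda w$.*

For finite-energy solutions see [BE]. A bounded solution is a constant plus $\mathcal N[qw^{q-1}\psi]$. Green's identity with $\Lambda w$ shows that the constant vanishes, and iteration then gives finite energy.

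### 2.1 Weights

Fix a unit vector $e$. Let $P$ be the projection onto $\mathbb Re$, and $P^\perp=1-P$. For $L\ge1$ put $z_j=jLe$ and $\rho(z)=1+\min_j|z-z_j|$. For $a>1$, uniformly in $L$,
$$\Sigma_a(z):=\sum_{j\in\mathbb Z}\langle z-z_j\rangle^{-a}\asymp\rho^{-a}(1+\rho/L). \tag{2.1}$$
For functions $\phi$, sources $f$ and sequences $\xi$, define
$$\|\phi\|_b=\sup\frac{|\phi|}{\langle z/L\rangle^b\,\Sigma_{n-2}},\qquad \|f\|_b^*=\sup\frac{|f|}{\langle z/L\rangle^b\,\Sigma_{n+1/4}},\qquad \|\xi\|_b=\sup_j\frac{|\xi_j|}{\langle j\rangle^b}.$$
We work in two settings:

- the *plain* setting, where $b=0$;
- the *odd* setting, where $b=n-\frac94$ and functions and sources are odd under $z\mapsto-z$.

In both settings, solutions and data are assumed to have finite plain norms.

**Lemma 2.1.** *Uniformly in $L\ge1$:*

*(a) $\|\mathcal Nf\|_b\le C\|f\|^*_b$ in both settings.*

*(b) $\Sigma_{n-2}^{\,r}\le C\rho^{-1/4}\Sigma_{n+1/4}$ for all $r$ in a neighbourhood of $q$.*

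*Proof.* (a) First let $0\le a<n-3$. Use the inequalities
$$\langle z'/L\rangle^a\le C\langle z/L\rangle^a+CL^{-a}|z-z'|^a,\qquad |\cdot|^{a+2-n}*\langle\cdot\rangle^{-n-1/4}\le C\langle\cdot\rangle^{a+2-n},$$
together with $L^{-a}\Sigma_{n-2-a}\asymp(\rho/L)^a\Sigma_{n-2}$. They give $\|\mathcal Nf\|_a\le C\|f\|_a^*$ for all $f$.

For odd $f$, the kernel of $\mathcal N$ may be replaced by $\frac12(\Gamma(z-z')-\Gamma(z+z'))$. Its absolute value is at most
$$C\,\frac{\langle z/L\rangle}{\langle z'/L\rangle}\big(\Gamma(z-z')+\Gamma(z+z')\big).$$
Now apply the previous estimate with $a=b-1$.

(b) By (2.1), $\Sigma_{n-2}^r/\Sigma_{n+1/4}\le C\rho^{\,n-3/4-(n-3)r}$. At $r=q$ the exponent is $\frac4{n-2}-\frac74\le-\frac5{12}$. ∎

We will often use the following *tail principle*. A source that is $O(\rho^{-1/4}\Sigma_{n+1/4})$, and tends to zero uniformly on each set $\{\rho\le\rho_0\}$, tends to zero in $\|\cdot\|_0^*$.

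Also, if $V$ is periodic and $|V|\le C\Sigma_{n-2}^{q-1}$, then $\phi\mapsto\mathcal N[V\phi]$ is compact on continuous periodic functions with the plain norm. Indeed, by (b) we may cut $V$ off to $\{\rho\le\rho_0\}$. For $\|\phi\|_0\le1$, the functions $\mathcal N[V\phi]/\Sigma_{n-2}$ are then equicontinuous and have limits as $\rho\to\infty$, uniformly in $\phi$.

### 2.2 A periodic solution

Let $W=\sum_jw(\cdot-z_j)\asymp\Sigma_{n-2}$.

**Proposition 2.2.** *For all large $L$ there are $p(L)>q$ and a positive solution $U$ of $-\Delta U=U^{p(L)}$ in $\mathbb R^n$. It is even, $Le$-periodic, and invariant under the orthogonal maps fixing $e$. The function $p(L)$ is continuous, and*
$$|p(L)-q|+\sup|U/W-1|\to0\qquad\text{as }L\to\infty.$$

*Proof.* Let $\mathcal X$ be the space of continuous functions with these symmetries and finite plain norm. For small $\epsilon$ and small $\phi\in\mathcal X$ with $\phi(0)=0$, set
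$$\mathcal T(\phi,\epsilon)=W+\phi-\mathcal N[(W+\phi)^{q+\epsilon}]\in\mathcal X .$$
By Lemma 2.1, the second derivatives of $\mathcal T$ are bounded on a fixed ball, uniformly in $L$. By the tail principle, $\mathcal T(0,0)=\mathcal N[\sum_jw(\cdot-z_j)^q-W^q]\to0$. The derivative at the origin,
$$(\phi,\epsilon)\mapsto\phi-\mathcal N[qW^{q-1}\phi+\epsilon W^q\log W],$$
is Fredholm of index zero.

We claim that it has a uniformly bounded inverse for large $L$. Otherwise there is a sequence $L\to\infty$ with $\|\phi\|_0+|\epsilon|=1$ and images tending to zero. A local limit satisfies
$$-\Delta\phi=qw^{q-1}\phi+\epsilon w^q\log w,\qquad|\phi|\le Cw.$$
Differentiating $\int w^{q+1}\log w$ along dilations gives $\int w^q\log w\,\Lambda w=\frac1{q+1}\int w^{q+1}\neq0$. So testing with $\Lambda w$ gives $\epsilon=0$. The limit $\phi$ is even and vanishes at $0$, so it is zero by (K). The tail principle now gives $\|\phi\|_0\to0$ along the sequence, a contradiction.

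Hence $\mathcal T$ has a unique zero in a fixed small closed ball, and this zero tends to the origin. Put $U=W+\phi$ and $p(L)=q+\epsilon$. Uniqueness and local compactness give continuity in $L$. For $1<p\le q$ there is no positive periodic entire solution [GS, CGS], so $p(L)>q$. ∎

### 2.3 Linear response

Write $p=p(L)$, $V=pU^{p-1}$ and $\Pi=\{|z\cdot e|\le L/2\}$. Fix a nonzero radial function $0\le\zeta\in C_c^\infty(B_1)$, and set
$$Z=\nabla\zeta,\qquad Z_j=Z(\cdot-z_j),\qquad Q=\int\nabla U\otimes Z .$$
The matrix $Q$ is a combination of $P$ and $P^\perp$. It tends to $\frac1n(\int w^q\zeta)\,\mathrm{Id}$ as $L\to\infty$. Consider the system
$$\phi=\mathcal N\Big[V\phi+\sum_jc_j\cdot Z_j+f\Big],\qquad\int\phi Z_j=-Q\xi_j\quad(j\in\mathbb Z). \tag{2.2}$$
Here $\xi_j\in\mathbb R^n$ represents the displacement of the $j$-th bubble. In the odd setting, the sequences $\xi$ and $c$ are even.

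**Proposition 2.3.** *For every large $L$ there are a constant $C_L$ and even real sequences $H^\parallel,H^\perp$ with*
$$\sum_k\langle k\rangle^{n-9/4}|H_k^\bullet|<\infty,\qquad\sum_kH_k^\bullet=0\qquad(\bullet=\parallel,\perp),$$
*such that the following hold, with $H_k=H_k^\parallel P-H_k^\perp P^\perp$.*

*(a) In both settings, solutions of (2.2) satisfy $\|\phi\|_b+\|c\|_b\le C_L(\|\xi\|_b+\|f\|_b^*)$.*

*(b) In the odd setting, let $f_0$ be bounded, odd, $Le$-periodic and zero for large $\rho$. Then*
$$\Big|Qc_0+\sum_kH_k\xi_k+\int_\Pi f_0\nabla U\Big|\le C_L\|f-f_0\|_b^* .$$

*(c) The sequences $A_i^\bullet=\sum_{k>|i|}(k-|i|)H_k^\bullet$ are summable, and their Fourier series $\hat A^\bullet(\theta)$ are strictly positive.*

The definition of $A^\bullet$ is chosen so that
$$\sum_kH^\bullet_k\xi_k=\sum_iA_i^\bullet(\xi_{i+1}-2\xi_i+\xi_{i-1}). \tag{2.3}$$

*Proof.* In this proof $o(1)$ refers to $L\to\infty$, and $C$ is independent of $L$.

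The functions $\partial_iU$ and $\Lambda_j=U+\alpha^{-1}(z-z_j)\cdot\nabla U$ are annihilated by $\Delta+V$. Take a radial $\chi\in C_c^\infty(B_{1/3})$ equal to $1$ on $B_{1/4}$, and put $\chi_j=\chi((\cdot-z_j)/L)$. Set
$$t_j=-\frac{\phi(z_j)}{U(0)},\qquad\Psi_j=-\xi_j\cdot\nabla U-t_j\Lambda_j,\qquad\psi=\phi-\sum_j\chi_j\Psi_j .$$
Then $\psi(z_j)=0$ and $\int\psi Z_j=0$. With $\tilde\xi=\xi/L$, define the finite quantity
$$\mathcal S=\|t\|_b+\|\tilde\xi\|_b+L^{n-1}\|c\|_b+L^n\|f\|_b^*+\sup\frac{|\psi|}{\langle z/L\rangle^b\min(\Sigma_{n-2},L^{2-n})}.$$

*Step 1: expansion away from the bubbles.* We have
$$\psi=\mathcal N\Big[V\psi+\sum_jc_j\cdot Z_j+f\Big]+\mathcal N\Big[\sum_j[\Delta,\chi_j]\Psi_j\Big].$$
Lemma 2.1(b) gives $\|V\psi\|_b^*\le CL^{-1/4}\mathcal S$. So the first term is $o(\mathcal S)$ in $\|\cdot\|_b$.

Rescale functions by $\tilde\phi(y)=\omega_nw_0^{-1}L^{n-2}\phi(Ly)$. By Proposition 2.2 and elliptic estimates, $\tilde U\to\mathcal G:=\sum_j\Gamma(\cdot-je)$ smoothly away from $\mathbb Ze$. So on the annulus $\frac15\le|y-je|\le\frac13$, the function $\tilde\Psi_j$ differs in $C^1$ by $o(|t_j|+|\tilde\xi_j|)$ from
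$$\Psi_j^\infty=-\tilde\xi_j\cdot\nabla\mathcal G-t_j\Big(\mathcal G+\tfrac2{n-2}(y-je)\cdot\nabla\mathcal G\Big).$$
The singular part of $\Psi_j^\infty$ at $je$ is $(t_j-\tilde\xi_j\cdot\nabla)\Gamma(\cdot-je)$. With $\chi$ centred at $je$, this singular part equals $\chi\Psi_j^\infty+\mathcal N[[\Delta,\chi]\Psi_j^\infty]$.

Apply Lemma 2.1(a) with period $1$. Outside the balls $B_{1/5}(je)$ we obtain
$$\tilde\phi=\sum_j(t_j-\tilde\xi_j\cdot\nabla)\Gamma(\cdot-je)+o(\mathcal S)\langle y\rangle^b\mathcal G, \tag{2.4}$$
and the sum is $O(\|t\|_b+\|\tilde\xi\|_b)\langle y\rangle^b\mathcal G$ there.

*Step 2: balancing identities.* For $\Psi=\Lambda_j$ or $\Psi=\partial_iU$, testing (2.2) with $\chi_j\Psi$ gives
$$\int\chi_j\Psi\,(c_j\cdot Z_j+f)=-\int\phi\,[\Delta,\chi_j]\Psi .$$
Note that $\int\Lambda_jZ_j=0$, and that $f$ contributes $O(L^{-n}\mathcal S\langle j\rangle^b)$. We insert (2.4) on the right. For harmonic functions with a pole at the centre of $\chi$, Green's formula gives
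$$-\int\phi[\Delta,\chi]\Psi=\langle-\Delta\phi^{\rm sing},\Psi^{\rm reg}\rangle-\langle-\Delta\Psi^{\rm sing},\phi^{\rm reg}\rangle .$$
Since $\nabla\mathcal G^{\rm reg}(je)=0$, the two choices of $\Psi$ yield $t_j\mathcal G^{\rm reg}+\phi^{\rm reg}$ and $\nabla^2\mathcal G^{\rm reg}\,\tilde\xi_j+\nabla\phi^{\rm reg}$, evaluated at $je$. Here $\phi^{\rm reg}$ is the regular part of the sum in (2.4). Explicitly, with a constant $C_n>0$,
$$\sum_{k\ne0}|k|^{2-n}\Big[t_j+t_{j+k}-\frac{n-2}k\,e\cdot\tilde\xi_{j+k}\Big]=o(\mathcal S)\langle j\rangle^b, \tag{2.5}$$
$$-C_nL^{n-1}Qc_j=\sum_{k\ne0}|k|^{-n}\Big[\big((n-1)P-P^\perp\big)(\tilde\xi_{j+k}-\tilde\xi_j)-k\,t_{j+k}\,e\Big]+o(\mathcal S)\langle j\rangle^b. \tag{2.6}$$

*Step 3: proof of (a).* Introduce the symbols
$$\mathsf a=\sum_{k\neq0}\frac{1+\cos k\theta}{|k|^{n-2}},\qquad\mathsf b=\sum_{k\neq0}\frac{k\sin k\theta}{|k|^{n}},\qquad\mathsf c=\sum_{k\neq0}\frac{1-\cos k\theta}{|k|^{n}} .$$
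In (2.5), $t$ is convolved with a sequence $a$ whose symbol is $\mathsf a>0$. By Wiener's lemma with polynomial weights, its convolution inverse $a'$ lies in $\ell^1(\langle k\rangle^{n-13/4})$. So convolution by $a'$ is bounded in the plain setting.

It is also bounded on odd sequences with $b=n-\frac94$. Indeed, $(ka'_k)=-a'*(ka_k)*a'$, and the first differences of $ka_k$ are $O(\langle k\rangle^{2-n})$. Hence $\sum_k\langle k\rangle^{b}|a'_{k+1}-a'_k|<\infty$. For odd $r$, pair the terms $\pm k$ with $k>2|j|$ in $\sum_ka'_{j-k}r_k$. This bounds the sum by $C\langle j\rangle^b\|r\|_b$.

The other kernels in (2.5) and (2.6) lie in $\ell^1(\langle k\rangle^b)$. Therefore
$$\|t\|_b+L^{n-1}\|c\|_b\le C\|\tilde\xi\|_b+o(\mathcal S).$$
By (2.4), the last term of $\mathcal S$ obeys the same bound outside the balls $B^j=B_{L/4}(z_j)$. In $B^j$ we have $-(\Delta+V)\psi=c_j\cdot Z_j+f$, and we claim that
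$$\sup_{B^j}|\psi|\le C\Big(\sup_{\partial B^j}|\psi|+|c_j|+\langle j\rangle^b\|f\|_b^*\Big).$$

If not, there is a sequence $L\to\infty$ for which the left side is $1$ and the bracket tends to $0$. By (K) and the conditions $\psi(z_j)=0$, $\int\psi Z_j=0$, the functions $\psi(z_j+\cdot)$ tend to zero locally. Since $V\le C\langle z-z_j\rangle^{-4}$ in $B^j$, we get $|\Delta\psi|\le o(1)\langle z-z_j\rangle^{-3}$. The function $\mathcal N[\langle\cdot\rangle^{-3}]$ is bounded, so the maximum principle gives $\sup_{B^j}|\psi|\to0$, a contradiction.

Absorbing $o(\mathcal S)$, we find $\mathcal S\le C(\|\tilde\xi\|_b+L^n\|f\|_b^*)$. This proves (a).

*Step 4: proof of (b).* For data that are periodic with period a multiple of $Le$, (2.2) is a Fredholm problem of index zero for $(\phi,c)$. By the plain estimate it is uniquely solvable. Periodic approximation and the same estimate give a unique solution for $f=0$ and any bounded $\xi$. This solution is odd if $\xi$ is even.

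For $f=0$ and even $\xi$, the map $\xi\mapsto-Qc_0$ is bounded in $\|\cdot\|_{n-9/4}$. Truncations of a bounded sequence converge in this norm. Hence $-Qc_0=\sum_kH_k\xi_k$, with $H$ even and summable as stated. The symmetries of $U$ give the stated form of $H_k$. The solutions $\partial_iU$ give $\sum_kH_k=0$.

For $\xi=0$ and $f=f_0$, the solution is $Le$-periodic. Testing with $\nabla U$ over $\Pi$ gives $Qc_0+\int_\Pi f_0\nabla U=0$. Subtracting these two particular solutions and using (a) proves (b).

*Step 5: proof of (c).* Take $f=0$ and eliminate $t$ from (2.5) and (2.6). It follows that $C_nL^nH^\perp$ and $C_nL^nH^\parallel$ converge in $\ell^1(\langle k\rangle^{n-9/4})$ to the kernels with symbols
$$-\mathsf c\qquad\text{and}\qquad-(n-1)\mathsf c+(n-2)\,\mathsf b^2/\mathsf a .$$
Since $\sin^2=(1+\cos)(1-\cos)$, the Cauchy–Schwarz inequality gives $\mathsf b^2\le\mathsf a\mathsf c$. So both symbols are at most $-\mathsf c\le-(2-2\cos\theta)$. As $n-\frac94>2$, the sequences $C_nL^nA^\bullet$ converge in $\ell^1$. By (2.3), their limits have Fourier series at least $1$. ∎

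**Choice of $p_n$.** Choose $L_0\ge10$ so that Propositions 2.2 and 2.3 hold for $L\ge L_0$. We also require that, for these $L$, the exponent $p(L)$ is less than $\frac{n+1}{n-3}$ and is admissible in Lemma 2.1(b). Put $p_n=p(L_0)$. By continuity, each $p\in(q,p_n)$ equals $p(L)$ for some $L\ge L_0$.

From now on $p$ is fixed, and we rescale $U$ and $\zeta$ so that **the period is $L=1$**. Proposition 2.3 remains valid, with $H$ multiplied by a positive constant. We now have $\operatorname{supp}\zeta\subset B_{1/10}$ and
$$\Sigma_a\asymp\rho^{1-a},\qquad U\asymp\rho^{3-n},\qquad U^p\le C\rho^{1/2-n},\qquad V\le C\rho^{-8/3}. \tag{2.7}$$
Put $\mathfrak m=\int_\Pi U^p$ and $E=(\frac12-\frac1{p+1})\int_\Pi U^{p+1}$.

## 3. Reduction to a problem about polygons

Let $d$ be the distance on $M$, taken to be Euclidean for a domain. The Green function of $-\Delta_g+h$ satisfies the standard estimates
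$$0\le G\le Cd^{2-n},\qquad G=\omega_nd^{2-n}-\mathcal H+O(d^{4-n}). \tag{3.1}$$
Here $\mathcal H=0$ on a closed manifold. On a domain, $\mathcal H$ is the regular part of the Dirichlet Green function of $-\Delta$. The second estimate follows from the first: applying $-\Delta_g+h$ to the indicated parametrix (cut off in the closed case) leaves an error $O(d^{2-n})$.

For a domain, let $\delta\in C_c^\infty(\mathbb R^n)$ be positive in the interior of $M$ and equal to the signed distance near $\partial M$.

### 3.1 Polygons

We identify $x=(x_j)_{j\in\mathbb Z/m}$ with the closed geodesic polygon that passes through $x_j$ at time $j/m$. Let $s_j=m\,d(x_j,x_{j+1})$, and let $T_j$ be the unit vector at $x_j$ pointing to $x_{j+1}$. At $x_j$, the projections $P$ and $P^\perp$ refer to $T_j$.

Let $S$ be the shift: $(SX)_j$ is $X_{j+1}$, parallel transported to $x_j$. We use the inner product $\langle X,X'\rangle=\frac1m\sum_jX_j\cdot X'_j$ and the corresponding norms $\|\cdot\|_{L^r}$. Put
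$$D=m(S-1),\qquad \|X\|_{H^1}^2=\|X\|_{L^2}^2+\|DX\|_{L^2}^2,\qquad\sigma=-D^*s,\qquad\kappa=-D^*T .$$
Thus $\sigma$ is the discrete derivative of the speed, and $\kappa$ is the discrete curvature.

For a domain, the repulsion from the boundary is described by
$$\nu_j=\nabla\delta(x_j),\qquad\varpi_j=C_U\,m\Big(\frac{s_j}{m\,\delta(x_j)}\Big)^{n-2},\qquad C_U=(n-3)2^{2-n}\omega_{n-1}\mathfrak m^2 .$$
On a closed manifold, all terms containing $\varpi$ are omitted.

Let $\mathcal C_m(K)$ be the open set of polygons with interior vertices such that
$$s_j,\ |\sigma_j|,\ |\kappa_j|,\ \varpi_j<K,\qquad m\,d(x_i,x_j)>|i-j|/K\quad(i\neq j),$$
where $|i-j|$ is the cyclic distance. In this section $K$ is fixed, and $o(1)$ refers to $m\to\infty$, uniformly in $x\in\mathcal C_m(K)$ and in $j$.

Define $\mathsf A^\bullet=\sum_{|k|\le m}A_k^\bullet S^k$. These operators are symmetric and commute with $D$. For large $m$, Proposition 2.3(c) shows that they are uniformly positive definite. By Wiener's lemma they also have uniformly bounded inverses on $L^\infty$. Since $\|S^kX-X\|_{L^\infty}\le(|k|/m)^{1/2}\|DX\|_{L^2}$ for $|k|\le m$,
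$$\|\mathsf A^\perp X-\hat A^\perp(0)X\|_{L^\infty}=o(1)\|X\|_{H^1}. \tag{3.2}$$
Set
$$F^\parallel=\mathsf A^\parallel\sigma,\qquad F^\perp=-P^\perp(\mathsf A^\perp\kappa+\varpi\nu).$$
The scalar sequence $F^\parallel$ has mean zero.

The bound $\varpi_j<K$ gives $m\delta(x_j)\ge c\,m^{1/(n-2)}$. Apply Taylor's formula to $\delta(x_{j+k})>0$ with $k\approx\pm m\sqrt{\delta(x_j)}$. We find
$$|\nu_j\cdot T_j|^2\le C\delta(x_j),\qquad\varpi_j\delta(x_j)=o(1). \tag{3.3}$$
Also $T\cdot S^k\kappa=O(\langle k\rangle/m)$. Consequently
$$F^\perp=-\mathsf A^\perp\kappa-\varpi\nu+o(1). \tag{3.4}$$

**Proposition 3.1.** *For large $m$ there is a $C^1$ function $\Phi$ on $\mathcal C_m(K)$ such that*
$$\Phi=\frac Em\sum_js_j^\beta+o(1),\qquad\nabla\Phi=s^{\beta-2}F^\parallel\,T+s^{\beta-1}F^\perp+o(1), \tag{3.5}$$
*where the gradient is taken with respect to $\langle\cdot,\cdot\rangle$ and its error is measured in $L^\infty$. Each critical point $x$ of $\Phi$ yields a solution $u_m$ of (1.1) with $\max u_m\asymp m^\alpha$ and*
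$$m^{\beta-1}\int_M\varphi\,u_m^{p+1}\,dv_g=\Big(\int_\Pi U^{p+1}\Big)\frac1m\sum_js_j^\beta\varphi(x_j)+o(1)\qquad(\varphi\in C(M)). \tag{3.6}$$

The proof occupies the rest of this section.

### 3.2 The projected equation

Replace $g$ by $m^2g$ and $h$ by $m^{-2}h$. Until the end of Section 3, distances, integrals and $G$ refer to these rescaled data.

Put $\rho=1+\min_jd(\cdot,x_j)$. The definition of $\mathcal C_m(K)$ gives $\sum_j(1+d(\cdot,x_j))^{-a}\asymp\rho^{1-a}$ for $a>1$. Summing over the vertices as in Lemma 2.1, we obtain
$$\int_Md(\cdot,z')^{2-n}\rho(z')^{3/4-n}\,dz'\le C\rho^{3-n},\qquad\int_{B_r}\rho^{3/4-n}\le Cr \tag{3.7}$$
for every ball of radius $r\ge1$.

The *$j$-th chart* is $z\mapsto\exp_{x_j}(s_jz)$, with the direction $T_j$ identified with $e$. In this chart a function $u$ is read as $s_j^\alpha u$, and a source $f$ as $s_j^{\alpha+2}f$. Let $Z_j^x=Z(s_j^{-1}\exp_{x_j}^{-1}(\cdot))$, which takes values in $T_{x_j}M$. We solve
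$$u=G\Big[u_+^p+\sum_jc_j\cdot Z_j^x\Big],\qquad\int uZ_j^x=0\quad\text{for all }j, \tag{3.8}$$
in the norm $\sup\rho^{n-3}|u|+\max|c_j|$.

*Approximate solution.* The function $f_*=U^p\langle z\rangle^{-n-1/2}/\Sigma_{n+1/2}$ is $O(\langle z\rangle^{-n-1/2})$, and its translates by $\mathbb Ze$ sum to $U^p$. Let $f_x$ be the sum over $j$ of the sources that read $f_*1_{\{|z|<\log m\}}$ in the $j$-th chart. Put $W_x=G[f_x]$.

Then $0\le W_x\le C\rho^{3-n}$. In every chart $f_x\to U^p$ locally uniformly, so $W_x\to U$ by Liouville's theorem. By the tail principle, $(W_x,0)$ solves (3.8) up to an error $o(1)$.

*Linearization.* The linearization of (3.8) at $(W_x,0)$ is Fredholm of index zero. Suppose that, along a sequence $m\to\infty$, it maps pairs $(\phi,c)$ of norm $1$ to elements tending to $0$. In any sequence of charts, a subsequential limit solves (2.2) with $f=0$ and $\xi=0$. The integral form again follows from Liouville's theorem.

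This limit vanishes by Proposition 2.3(a). Hence $\max|c_j|\to0$, and $\phi\to0$ uniformly on each set $\{\rho\le\rho_0\}$. The tail principle gives a contradiction. So the inverse of the linearization is uniformly bounded.

*Solution.* By (2.7) and (3.7), the derivative of $u\mapsto G[u_+^p]$ is Hölder continuous on bounded sets, uniformly in $m$. The contraction principle gives a solution $(u,c)$ of (3.8) at distance $o(1)$ from $(W_x,0)$, unique in a ball of fixed radius. By the implicit function theorem it is $C^1$ in $x$. It satisfies
$$|u|\le C\rho^{3-n},\qquad\max|c_j|=o(1),\qquad u\to U\ \text{locally uniformly in every chart}. \tag{3.9}$$

Define
$$\Phi(x)=\frac1m\int\Big(\frac12|\nabla u|^2+\frac{h}{2m^2}u^2-\frac{u_+^{p+1}}{p+1}\Big)=\frac1m\Big(\frac12-\frac1{p+1}\Big)\int u_+^{p+1}.$$
Then (3.9) gives the first formula in (3.5). It also gives (3.6) and $\max u_m\asymp m^\alpha$ for $u_m=m^\alpha u$.

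Let $X$ be a variation of $x$, measured for the moment in the rescaled metric. Differentiating the constraints in (3.8) gives
$$m\,d\Phi(X)=-\sum_jc_j\cdot\int u\,\nabla_XZ_j^x .$$
In the $j$-th chart,
$$\nabla_XZ_j^x=-s_j^{-1}\big(X_j+ds_j(X)\,z\big)\cdot\nabla Z+o(|X_j|),$$
and $\int U\,(z\cdot\nabla)Z=0$ by parity. Let $c^{(j)}=s_j^{\alpha+2}c_j$ be the multiplier $c_j$ read in the $j$-th chart. Returning to the original inner product, we obtain
$$(\nabla\Phi)_j=-m\,s_j^{\beta-1}Qc^{(j)}+o\big(m\max_i|c_i|\big). \tag{3.10}$$

At a critical point this forces $c=0$. Then $u=G[u_+^p]$ is positive in the interior, and $u_m$ solves (1.1). It remains to prove
$$-mQc^{(j)}=s_j^{-1}F_j^\parallel T_j+F_j^\perp+o(1), \tag{3.11}$$
which together with (3.10) gives the second formula in (3.5).

### 3.3 The force on a bubble

The idea is that only the odd part of $u$ about $x_j$ contributes to $c^{(j)}$, and this odd part satisfies a linear equation.

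Work in the $j$-th chart and renumber the vertices so that $j=0$. Write $\varphi^o(z)=\frac12(\varphi(z)-\varphi(-z))$, and take $b=n-\frac94$. Choose $R\in\mathbb Z+\frac12$ with $R\sim m^{2/5}$.

On $B_{CR}$ the metric is Euclidean up to $O(R^2/m^2)=o(1/m)$. For $|k|\le CR$, the vertex $x_k$ has coordinates $ke+\xi_k$. Here $\xi_0=\xi_1=0$, and the second differences of $\xi$ are $O(1/m)$. Hence $\xi_k=O(k^2/m)=o(1)$. For each fixed $k$,
$$m(\xi_{k+1}-2\xi_k+\xi_{k-1})=s_0^{-1}\sigma_ke+(S^k\kappa)_0+o(1). \tag{3.12}$$
On $B_R$, the weight $\rho$ is comparable to the weight of the straight chain, which we use on $\mathbb R^n$. By (3.9) in the neighbouring charts, $u-U\to0$ uniformly on $B_R\cap\{\rho\le\rho_0\}$ for each $\rho_0$.

*Step 1: the reflected field.* Let $f=u_+^p+\sum_kc_k\cdot Z_k^x$ and $\mathcal E=\int\mathcal H(\cdot,z')f(z')\,dz'$. Put $\mathbf g=\nabla\mathcal E(0)$. On a closed manifold $\mathcal E=0$.

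For a domain, extend $u$ and $f$ by $0$, and extend $\mathcal E$ by $\mathcal Nf$. Put $r_*=m^{1/(n-2)}$. All vertices are at distance at least $cr_*$ from the boundary, so the maximum principle gives $|\mathcal E|\le Cr_*^{3-n}$ everywhere. Since $\mathcal E$ is harmonic in $B_{cr_*}$,
$$|\mathcal E^o(z)|\le C|z|/m\ \text{ on }\mathbb R^n,\qquad\mathcal E^o=\mathbf g\cdot z+o(1/m)\ \text{ locally uniformly}. \tag{3.13}$$
We claim that
$$m\,\mathfrak m\,\mathbf g=-\varpi_0\nu_0+o(1). \tag{3.14}$$

Let $r=m\delta(x_0)/s_0$ and argue along subsequences. If $r/r_*\to\infty$, both $m\mathbf g$ and $\varpi_0$ tend to zero, the former by the gradient estimate.

Otherwise $r\asymp r_*$, and we rescale by $1/r$. The domain converges to a half-space $\{y\cdot\nu>-1\}$, where $\nu=\lim\nu_0$ is orthogonal to $e$ by (3.3). The rescaled measures $r^{-1}f\,dz$ converge to $\mathfrak m$ times length on $\mathbb Re$, with tails controlled by (3.7). The rescaled $\mathcal H$ converges to the regular part of the Green function of the half-space. Hence, near $y=0$,
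$$r^{n-3}\mathcal E(ry)\to\mathfrak m\,\omega_{n-1}|P^\perp y+2\nu|^{3-n}.$$
These functions are harmonic, so we may differentiate at $0$. This gives (3.14).

*Step 2: the odd part of $u$.* By (3.1) and (3.7),
$$u=\omega_n\int_Md(\cdot,z')^{2-n}f(z')\,dz'-\mathcal E+O(m^{-2}\log m).$$
Split the integral at $\partial B_R$. The inner part is $\mathcal N[1_{B_R}f]+o(1/m)$. By (3.7), the odd part of the outer integral is $O(|z|R^{2-n})$ for $|z|\le R/2$, and it is $O(\rho^{3-n})$ for $R/2\le|z|\le R$.

Since $\langle z\rangle^b\rho^{3-n}\ge\langle z\rangle^{3/4}$, both bounds are $O(R^{-b}\langle z\rangle^b\rho^{3-n})$. Moreover $R^{-b}\le Cm^{-11/10}$. So the function $\phi=\mathcal N[1_{B_R}f^o]$ satisfies $\|\phi\|_0\le C$ and
$$u^o=\phi-\mathcal E^o+o(1/m)\langle z\rangle^b\rho^{3-n}\quad\text{in }B_R. \tag{3.15}$$

*Step 3: the equation for $\phi$.* For $|k|<R$ we have
$$Z_k^x=Z\big(\tfrac{s_0}{s_k}(z-ke-\xi_k)\big)+o(1/m),\qquad s_0/s_k=1+O(|k|/m). \tag{3.16}$$
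Put $\bar c_k=\frac12(c_k+c_{-k})$ and $\bar\xi_k=\frac12(\xi_k+\xi_{-k})$ for $|k|<R$, and set both to zero otherwise. Define $f_1$ by
$$1_{B_R}f^o=V\phi+\sum_k\bar c_k\cdot Z_k+f_1 .$$
On $B_R$ we have $(u_+^p)^o=\tilde Vu^o$, where $0\le\tilde V\le CV$. Also $\tilde V-V\to0$ uniformly where $\rho$ is bounded. The contributions to $f_1$, measured in $\|\cdot\|_b^*$, are as follows.

- Replacing $Z_k^x$ by $Z_k$ costs $o(1/m)$, by (3.16) and $c_k=o(1)$.
- The term $1_{B_R}(\tilde V-V)\phi$ is $o(\|\phi\|_b)$, by (2.7).
- The term $V\phi$ outside $B_R$ is $O(R^{-b})=o(1/m)$.
- The error in (3.15) contributes $o(1/m)$.
- The remaining term $-1_{B_R}\tilde V\mathcal E^o$ equals $-V\,\mathbf g\cdot z+o(1/m)$. This follows from (3.13) and the following consequence of (2.7):

$$V|z|\le C\langle z\rangle^{-1/6}\,\langle z\rangle^b\rho^{3/4-n}. \tag{3.17}$$

Thus
$$\|f_1+V\,\mathbf g\cdot z\|_b^*=o(\|\phi\|_b)+o(1/m). \tag{3.18}$$

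Next, the constraints in (3.8), together with (3.16) and the evenness of $U$ about $ke$, give
$$\int uZ_k=-Q\xi_k+o(\langle k\rangle^2/m)\qquad(|k|<R).$$
Define $\xi'$ by $\int\phi Z_k=-Q\xi_k'$. For $|k|<R$ use (3.13) and (3.15), and for $|k|>R$ use $\|\phi\|_0\le C$. We obtain
$$\Big\|\xi'-\bar\xi-\Big(\int\zeta\Big)Q^{-1}\mathbf g\Big\|_b=o(1/m). \tag{3.19}$$
Proposition 2.3(a) now gives $\|\phi\|_b=O(1/m)$. So the right side of (3.18) is $o(1/m)$.

*Step 4: conclusion.* By (3.3) and (3.14), $e\cdot\mathbf g=o(1/m)$. Apply Proposition 2.3(b) with $f_0=-V\,(P^\perp\mathbf g\cdot z)1_{\{\rho\le\rho_0\}}$. By (3.17) and (3.18),
$$m\|f_1-f_0\|_b^*\le o(1)+C\rho_0^{-1/6}.$$
Since $V\nabla U=\nabla U^p$, integration by parts gives $\int_\Pi f_0\nabla U=\mathfrak mP^\perp\mathbf g+O(\rho_0^{-1/2}/m)$.

Let $m\to\infty$ and then $\rho_0\to\infty$. Using (3.19) and $\sum_kH_k=0$, we get
$$-Qc_0=\sum_{0<k<R}H_k(\xi_k-2\xi_0+\xi_{-k})+\mathfrak m\,\mathbf g+o(1/m).$$
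Write each bracket as a sum of second differences, as in (2.3). Then (3.12), dominated convergence, (3.14) and (3.4) give (3.11). This proves Proposition 3.1. ∎

## 4. Existence of a critical point

Scale the original metric so that the shortest noncontractible loops (case I), or $\gamma$ (case II), have length $1$.

**Case I.** Let $\mathcal K$ be the set of unit-speed shortest noncontractible loops in $M$. It is nonempty by the Arzelà–Ascoli theorem. Each such loop is simple: otherwise it splits into two shorter loops, one of which is noncontractible.

These loops are $C^{1,1}$, with curvature at most some $\kappa_*$. On a closed manifold they are geodesics. In a domain, project the chord of a short arc of length $2t$ onto $M$. The projection is $(1+Ct^2)$-Lipschitz along the chord, so minimality forces the chord to have length at least $2t-Ct^3$. The parallelogram law then bounds the second difference of the loop by $Ct^2$.

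So $\mathcal K$ is a $C^1$-compact set of embeddings. Let $\mathcal O$ be the set of noncontractible polygons, and put $Y=0$.

**Case II.** Let $\mathcal K=\{\gamma(\cdot+t_0):t_0\in\mathbb R/\mathbb Z\}$ and $\kappa_*=0$. Let $\mathcal O$ be the set of polygons in a small fixed $C^1$-neighbourhood of $\mathcal K$. For polygons, $C^1$-closeness means uniform closeness of positions and one-sided velocities.

Each polygon in $\mathcal O$ is a normal graph $\exp_\gamma y$. Let $I$ be the index form of $\gamma$. Let $y_1,\dots,y_l$ be $L^2$-orthonormal normal eigenfields for its negative eigenvalues $-\lambda_1,\dots,-\lambda_l$. Put $Y=(\int y\cdot y_i)_{i\le l}$. By nondegeneracy, if $\mathcal O$ is small enough,
$$\operatorname{Length}(x)\ge1+c\|y\|_{H^1}^2-C|Y|^2 . \tag{4.1}$$

**The block.** Put $K_1=1+\kappa_*\|A^\perp\|_{\ell^1}$. Given $K$, choose $\tau=\tau_m\to0$ so slowly that $\tau\ge1/\log m$ and the $o(1)$ terms in (3.2), (3.4) and (3.5) are $o(\tau^2)$. Write
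$$\Xi=(F^\parallel,Y),\qquad|\Xi|=\max(\|F^\parallel\|_{L^\infty},|Y|),$$
and define
$$\mathcal B=\big\{x\in\mathcal C_m(K)\cap\mathcal O:\ \Phi\le E(1+\tau^2),\ \ \|F^\perp\|_{L^\infty}\le K_1,\ \ |\Xi|\le\tau\big\}.$$

**Lemma 4.1.** *If $K$ is large enough, then $\mathcal B$ is compact for all large $m$. Uniformly on $\mathcal B$, we have $\sigma=O(\tau)$, $s=1+O(\tau)$ and $\operatorname{dist}_{C^1}(x,\mathcal K)\to0$. In case II, also $\|y\|_{H^1}=O(\tau)$.*

*Proof.* Inverting $\mathsf A^\parallel$ gives $\sigma=O(\tau)$. So each $s_j$ is within $O(\tau)$ of the mean of $s$, which is the length. Then (3.5) gives $\operatorname{Length}(x)\le1+C\tau^2$.

Since $|\kappa|<K$, any sequence of such polygons with $m\to\infty$ has a $C^1$-convergent subsequence. In case I the limit is noncontractible and has length at most $1$, so it lies in $\mathcal K$. In case II we use (4.1). This proves the asymptotic statements.

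For compactness, it suffices to show that the inequalities defining $\mathcal C_m(K)$ hold on $\mathcal B$, for large $m$, with a constant independent of $K$. For $s$, $\sigma$ and $d(x_i,x_j)$ this follows from the above. By (3.4), the bound for $\kappa$ follows from a bound for $\varpi$.

To bound $\varpi$, let $j$ minimize $\delta(x_j)$. Then $\max\varpi=\varpi_j+o(1)$. We may assume that $x_j$ is near $\partial M$, so that $|\nu_j|=1$. Put $\pi_i=(k-|i|)_+/k^2$, with $k$ fixed so large that
$$K\|A^\perp*\pi-\hat A^\perp(0)\pi\|_{\ell^1}\le1 .$$
Since $\delta(x_{j\pm k})\ge\delta(x_j)$, Taylor's formula gives
$$\sum_i\pi_i\,\kappa_{j+i}\cdot\nu_j=\frac{m^2}{k^2}(x_{j+k}-2x_j+x_{j-k})\cdot\nu_j+o(1)\ge-\|\nabla^2\delta\|_\infty-o(1).$$
Because $m\delta(x_j)\to\infty$, we have $\varpi_{j+i}\nu_{j+i}=\varpi_j\nu_j+o(1)$ for $|i|\le k$. Averaging (3.4) with the weights $\pi_i$ therefore gives
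$$\varpi_j\le K_1+\hat A^\perp(0)\|\nabla^2\delta\|_\infty+1+o(1).\qquad∎$$

Fix such a $K$.

**Lemma 4.2.** *Let $m$ be large, and let $x\in\mathcal B$ with $\nabla\Phi(x)\ne0$. There is a variation $X$ with $d\Phi(X)<0$ such that*

- *$d|F_j^\perp|(X)<0$ whenever $|F_j^\perp|=K_1$;*
- *$d|F_j^\parallel|(X)>0$ whenever $|F_j^\parallel|=\tau$;*
- *$d|Y|(X)>0$ if $|Y|=\tau$.*

*Proof.* Suppose that this fails along a sequence $m\to\infty$. By Gordan's theorem of the alternative, there are multipliers, not all zero, such that
$$\mu_0\,d\Phi(X)+\langle v,\nabla_XF^\perp\rangle-\langle\eta,\nabla_XF^\parallel\rangle=\mu\,d|Y|(X)\qquad\text{for all }X.$$
Here $\mu_0,\mu\ge0$, and $v_j$ and $\eta_j$ are nonnegative multiples of $F_j^\perp$ and $F_j^\parallel$. Each of $v_j,\eta_j,\mu$ vanishes unless the corresponding constraint is active. In particular $v_j\perp T_j$.

The first variation formula and the Jacobi equation on an edge give
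$$\nabla_Xs=T\cdot DX,\qquad\nabla_XT=s^{-1}P^\perp DX+O(\|X\|_{L^\infty}/m),\qquad\nabla_XS=O(\|X\|_{L^\infty}/m).$$
Hence $\nabla_X\kappa=-D^*(s^{-1}P^\perp DX)+O(\|X\|_{L^\infty})$ and $\nabla_X\mathsf A^\perp=O(\|X\|_{L^\infty})$. With $\varpi'_j=(n-2)\varpi_j/\delta(x_j)\ge0$, the identity becomes
$$\begin{aligned}\mu_0\,d\Phi(X)&+\langle\mathsf A^\perp Dv,s^{-1}P^\perp DX\rangle+\langle\varpi'\,\nu\cdot v,\nu\cdot X\rangle+\langle\mathsf A^\parallel D\eta,T\cdot DX\rangle\\&=\mu\,d|Y|(X)+O(\|v\|_{L^2}\|X\|_{H^1}).\end{aligned} \tag{4.2}$$
Put $\|v\|_\star^2=\|v\|_{H^1}^2+\langle\varpi',(\nu\cdot v)^2\rangle$.

If $|Y|=\tau$, let $y_*=\tau^{-1}\sum_iY_iy_i$. Extend it to a tube around $\gamma$ as a vertical field in Fermi coordinates, constant on each fibre. Each $Y_i$ is the integral over the polygon of the smooth one-form $(y\cdot y_i)\,dt$. So Lemma 4.1 gives
$$d|Y|(X)=\langle y_*,X\rangle+o(\|X\|_{L^2}),\qquad y_*\cdot T=o(1).$$

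*Test with $X=\eta T$.* By (3.5), $d\Phi(X)\ge0$, because $|F_j^\parallel|=\tau$ wherever $\eta_j\neq0$. Since $F^\parallel$ has mean zero, $\eta$ takes both a nonnegative and a nonpositive value. Thus $\|\eta\|_{L^\infty}\le\|D\eta\|_{L^2}$.

We have $T\cdot DX=D\eta+O(|S\eta|/m)$ and $P^\perp DX=O(|S\eta|)$. Also $\varpi'(\nu\cdot T)^2\le C$ by (3.3). So (4.2) and the positivity of $\mathsf A^\parallel$ give
$$\|\eta\|_{H^1}\le C\|v\|_\star+o(\mu). \tag{4.3}$$

*Test with $X=v$.* Again $d\Phi(v)\ge0$. Since $v\perp T$, we have $T\cdot Dv=O(|Sv|)$. The positivity of $\mathsf A^\perp$, the estimate $s=1+O(\tau)$ and (4.3) give
$$\|v\|_\star^2\le C\|v\|_{L^2}(\|v\|_\star+\mu). \tag{4.4}$$
If $\|v\|_\star+\mu=0$, then $\eta=0$. Then $\mu_0>0$ and $\nabla\Phi=0$, contrary to assumption. So we may normalize $\|v\|_\star+\mu=1$.

*The field $v$ tends to zero.* Along a subsequence, the polygons converge in $C^1$ to some $\gamma_\infty\in\mathcal K$. The fields $\kappa$ converge weak-* to the curvature of $\gamma_\infty$, and $v$ converges uniformly to a field $v_\infty$. Now
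$$K_1\|v\|_{L^1}=\langle F^\perp,v\rangle=-\langle\kappa,\mathsf A^\perp v\rangle-\langle\varpi,\nu\cdot v\rangle .$$
By the Cauchy–Schwarz inequality and (3.3), the last term is $O(\max_j(\varpi_j\delta(x_j))^{1/2})=o(1)$. Using (3.2), we obtain
$$K_1\|v_\infty\|_{L^1}\le\hat A^\perp(0)\kappa_*\|v_\infty\|_{L^1}.$$
By the choice of $K_1$, $v_\infty=0$. Then (4.4) and (4.3) give $\|v\|_\star\to0$, $\|\eta\|_{H^1}\to0$ and $\mu\to1$. This is a contradiction unless we are in case II with $|Y|=\tau$.

*Test with $X=y_*$.* In this remaining case, (4.2) gives $\mu_0\,d\Phi(y_*)=1+o(1)$. On the other hand, $-\langle\kappa,X\rangle=d\operatorname{Length}(X)$ for all $X$. So (3.2), (3.4) and (3.5) give
$$d\Phi(y_*)=\hat A^\perp(0)\,d\operatorname{Length}(s^{\beta-1}y_*)+o(\tau).$$
The edges are geodesics, so this first variation may be computed with any Lipschitz interpolation of the vertex values. Interpolate $s^{\beta-1}$ by a function within $O(\tau)$ of $1$ in Lipschitz norm. Since $\|y\|_{H^1}=O(\tau)$,
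$$d\operatorname{Length}(s^{\beta-1}y_*)=I(y,y_*)+O(\tau^2)=-\tau^{-1}\sum_i\lambda_iY_i^2+O(\tau^2)\le-c\tau .$$
Hence $d\Phi(y_*)<0$, a contradiction. ∎

### Proof of Theorem 1.1

Let $m$ be large, and suppose that $\Phi$ has no critical point in $\mathcal B$.

*The exit map.* The conditions in Lemma 4.2 are open and convex in $X$. A partition of unity therefore gives a smooth vector field near $\mathcal B$ that satisfies them at every point of $\mathcal B$.

By compactness, $\Phi$ decreases at a definite rate along its flow in $\mathcal B$, so every orbit leaves $\mathcal B$. An orbit cannot leave while $|\Xi|<\tau$. Once $|\Xi|=\tau$, it immediately enters $\{|\Xi|>\tau\}$. Hence the first point $\mathcal R(x)$ of the orbit of $x$ at which $|\Xi|=\tau$ depends continuously on $x\in\mathcal B$. Moreover $\mathcal R(x)=x$ when $|\Xi(x)|=\tau$.

*A disc of polygons.* Let $\mathbb D$ be the set of pairs $(\varphi,\theta)\in\mathbb R^m\times\mathbb R^l$ with $\sum_j\varphi_j=0$, $\max|\varphi_j|\le2\tau$ and $|\theta|\le2\tau$. In case I we take $l=0$. Define curves $\gamma_\theta$ as follows.

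- In case II, let $\gamma_\theta=\exp_\gamma(\sum_i\theta_iy_i)$.
- In case I, let $\gamma_\theta$ be a fixed loop in $\mathcal K$. For a domain, push it inside by the flow of $\nabla\delta$ for time $\tau^3$.

In both cases $\gamma_\theta$ has curvature at most $\kappa_*+o(1)$, and its length $\ell_\theta=1+o(1)$ satisfies $\ell_\theta\le1+C\tau^3$.

Let $s^0$ be the mean-zero solution of $-\mathsf A^\parallel D^*s^0=\varphi$. Then $s^0$ and $D^*s^0$ are $O(\tau)$. Let $\iota(\varphi,\theta)$ be the polygon inscribed in $\gamma_\theta$ that starts at $\gamma_\theta(0)$ and cuts off successive arcs of lengths $(\ell_\theta+s_j^0)/m$. The map $\iota$ is continuous.

Chords and arcs differ by $O(m^{-3})$, so
$$\Xi(\iota(\varphi,\theta))=(\varphi,\theta)+O(1/m). \tag{4.5}$$
Provided $K$ was chosen large, these polygons lie in $\mathcal C_m(K)\cap\mathcal O$. They satisfy $|\kappa|\le\kappa_*+o(1)$ and $\varpi=o(1)$, and hence $|F^\perp|<K_1$. Since $0<\beta<1$, Jensen's inequality and (3.5) give $\Phi\le E+o(\tau^2)$ on them. Thus, for $a\in\mathbb D$, we have $\iota(a)\in\mathcal B$ whenever $|\Xi(\iota(a))|\le\tau$.

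*The contradiction.* Consider the map from $\mathbb D$ to its linear span given by
$$a\longmapsto\begin{cases}\Xi(\mathcal R(\iota(a))),&|\Xi(\iota(a))|\le\tau,\\ \Xi(\iota(a)),&|\Xi(\iota(a))|\ge\tau .\end{cases}$$
It is continuous and never vanishes. By (4.5), it is within $o(\tau)$ of the identity on $\partial\mathbb D$, so it has degree one at $0$. This is impossible.

Hence $\Phi$ has a critical point in $\mathcal B$ for every large $m$. Proposition 3.1 gives a solution $u_m$ of (1.1) with $\max u_m\asymp m^\alpha$, so infinitely many of these solutions are distinct. The concentration statement follows from (3.6) and Lemma 4.1. ∎
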